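# The particle content of the $\mathscr P(\varphi)_2$ model on de Sitter space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barata, Jäkel and Mund constructed the unitary representation of $SO_0(1,2)$ carried by the $\mathscr P(\varphi)_2$ model on de Sitter space, and left its particle content open. We prove that, at every coupling, it consists of the vacuum, finitely many complementary series representations, and a tempered part with full support. This gives exponential mixing and, for weakly coupled light fields, an isolated atom in the Källén–Lehmann measure. In the massless weak-coupling limit, the decay exponents and two-time correlations converge to those of Starobinsky's stochastic equation.

## 1. Introduction

### 1.1 Previous results

Let $G=SO_0(1,2)$ act on two-dimensional de Sitter space of radius $1$. Fix a mass $\mu>0$ and a real polynomial $\mathscr P$ of degree $2n\ge4$ with positive leading coefficient. Building on [2], Barata, Jäkel and Mund [1] construct a unitary representation $U$ of $G$ on Fock space, an invariant unit vector $\Omega$, and a covariant Haag–Kastler net; see also [3]. We use three facts from this theory.

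* The rotation generator $K$ is the free one. The boost generators $L_1,L_2$ are the closures of $L_j^\circ+\int f_j\,{:}\mathscr P(\varphi){:}$, where $L_j^\circ$ is the free generator, $f_1=\cos$ and $f_2=\sin$ [1, Theorems 9.2.1, 9.3.2].
* $\Omega$ is proportional to the conditional expectation of $e^{-Q_+}$ given the time-zero field. Here $Q_+$ is the interaction on a Euclidean hemisphere, and $e^{-Q_+}$ has all moments [1, §8.4].
* Every invariant vector is a multiple of $\Omega$. This follows from the axioms verified in [1, §10.2] and Borchers–Buchholz [4, Corollary 4.4].

The last fact gives weak mixing, without a rate. In [1, §12.2] the authors ask for the particle content of the model, and whether its Källén–Lehmann measure has an isolated atom below the continuum.

Let $\mathcal C=L_1^2+L_2^2-K^2$ be the Casimir operator. The irreducible unitary representations of $G$ are:

* the trivial representation;
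* the complementary series $\mathsf C_\Delta$, $0<\Delta<\frac12$, with $\mathcal C=\Delta(1-\Delta)$;
* the principal series $\mathsf P_\Delta$, $\Delta\in\frac12+i\mathbb R$, with $\mathcal C=\Delta(1-\Delta)\ge\frac14$;
* the discrete series $\mathsf D_k^\pm$, $k\ge1$, with $\mathcal C=k(1-k)$.

The last two families are the tempered ones. The discrete series have no rotation-invariant vector, and the others have exactly one up to scalars.

Penedones, Salehi Vaziri and Sun [5] decomposed free and conformal theories. They found all principal and discrete series and finitely many complementary series, and they expect this structure in interacting theories. The authors of [6] note that they have no proof excluding a continuum of complementary series. Exponential decay of correlations ("quantum no-hair") is known for massive fields to all orders of perturbation theory [7, 8]. For massless fields, Starobinsky and Yokoyama [9] predict decay rates given by a Fokker–Planck operator. This prediction has been studied by formal expansions, for example in [10, 11]. To my knowledge none of these statements has been proved for the constructive model.

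### 1.2 New results

**Theorem 1.** For every $\mu$ and $\mathscr P$ as above there are $0\le N<\infty$ and $0<\Delta_1\le\dots\le\Delta_N<\frac12$ such that
$$U\cong \mathbf 1\oplus\mathsf C_{\Delta_1}\oplus\dots\oplus\mathsf C_{\Delta_N}\oplus U_{\rm temp},$$
with $U_{\rm temp}$ tempered. Every principal series lies in the support of $U_{\rm temp}$, and every discrete series occurs in it with infinite multiplicity.

No smallness or convexity is assumed. Since $\mathscr P$ may contain a quadratic term, massless and double-well models are included.

Let $\varrho$ be the spectral measure of $\mathcal C$ in the vector $\varphi(1)\Omega$, where $\varphi(1)$ is the integral of the time-zero field. On $(0,\infty)$ this is the Källén–Lehmann measure times a positive continuous density.

**Corollary 2.**

1. Put $\Delta_*=\Delta_1$ if $N\ge1$, and $\Delta_*=\frac12$ otherwise. For smooth vectors $\Phi,\Psi$ of $U$,
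$$|\langle\Phi,e^{itL_1}\Psi\rangle-\langle\Phi,\Omega\rangle\langle\Omega,\Psi\rangle|\le C_{\Phi,\Psi}(1+|t|)e^{-\Delta_*|t|}.$$
2. On $[0,\frac14]$ the measure $\varrho$ is a finite sum of atoms. If $\mu^2<\frac14$ and $\mathscr P$ is replaced by $\kappa\mathscr P$, then $\varrho$ converges weakly to a positive multiple of $\delta_{\mu^2}$ as $\kappa\downarrow0$. So for small $\kappa$ it has an isolated atom near $\mu^2$, below its continuous part.

Now fix a real polynomial $p$ of degree $2n\ge4$ with positive leading coefficient. Consider the model whose total potential, mass term included, is ${:}p(\varepsilon\varphi){:}$, Wick ordered as in §2. Let $0=\lambda_0<\lambda_1<\cdots$ be the eigenvalues of $-\frac1{4\pi}\partial_a^2+p'(a)\partial_a$ on $L^2(e^{-4\pi p}da)$. Let $a_t$ be the stationary solution of
$$da_t=-p'(a_t)\,dt+(2\pi)^{-1/2}dW_t .$$

**Theorem 3.** As $\varepsilon\to0$, we have $N\to\infty$ and $\Delta_k=\varepsilon^2\lambda_k+o(\varepsilon^2)$ for each $k\ge1$. If $F_1,F_2$ are bounded and continuous, and $f$ is real and smooth with $\int f=1$, then for $t\ge0$
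$$\big\langle F_1(\varepsilon\varphi(f))\Omega,\;e^{itL_1/\varepsilon^2}F_2(\varepsilon\varphi(f))\Omega\big\rangle\longrightarrow\mathbb E\big[\overline{F_1(a_0)}F_2(a_t)\big].$$

For the massless $\kappa\varphi^4$ model this gives $\Delta_k\sim\lambda_k\sqrt\kappa$. We do not determine the spectral type or multiplicity on the principal series, so the question of atoms for heavy fields remains open.

The main step is a Hardy inequality (Proposition 5.2): $L_1^2+L_2^2>\frac14$ on states of large energy on the time-zero circle. The kinetic energy is handled by conformal symmetry. States dominated by potential energy are excluded by a virial inequality with a nonlinear multiplier. We borrow the splitting of the field into a Gaussian and a regular part from [15, 16], and the form of the multiplier from soft thresholding [17].

## 2. The canonical setting

On $\mathbb T=\mathbb R/2\pi\mathbb Z$ let $\omega=|\partial_x|$. Let $\varphi_k$, $k\ge0$, be the coordinates of $\varphi$ in the real orthonormal trigonometric basis, with frequencies $\omega_k$ and $\omega_0=0$. Let $\xi$ be the mean-zero part of $\varphi$, and $\nu$ the Gaussian measure on $\xi$ with covariance $(2\omega)^{-1}$. Wick ordering refers to $\nu$.

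Put $\mathcal H=L^2(d\varphi_0\otimes\nu)$. With $\nabla=\delta/\delta\varphi$ we have $\nabla^*=-\nabla+2\omega\varphi$, and the momentum is $\Pi=-i(\nabla-\omega\varphi)$. Let $\mathscr S$ be the span of products of a Schwartz function of $\varphi_0$ and a polynomial in finitely many other $\varphi_k$.

For $0<\varepsilon\le1$ put $u=\varepsilon\varphi$, and let $a$ be the mean of $u$. Define
$$T(f)=\tfrac12\!\int\! f\,{:}\Pi^2+\varphi'^2{:},\quad M(f)=\!\int\! f\,{:}\Pi\varphi'{:},\quad V(f)=\!\int\! f\,{:}p(u){:},\quad V_2(f)=\!\int\! f\,{:}p''(u){:},$$
and $T=T(1)$, $P_j=M(f_j')$. Constants never depend on $\varepsilon$. An omitted index $j$ is summed over $1,2$; for example $\|L\Psi\|^2=\sum_j\|L_j\Psi\|^2$.

**Identification with [1].** The Fock space of [1] is $L^2$ of the Gaussian measure with covariance $(2\omega_\mu)^{-1}$. By [1, Chapter 4] and Stirling's formula,
$$\omega_\mu(k)\omega_\mu(k+1)=k(k+1)+\mu^2,\qquad \omega_\mu(k)=|k|+O(1/|k|).$$
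By Kakutani's theorem this measure is equivalent to $d\varphi_0\otimes\nu$. This identifies Fock space with $\mathcal H$, preserving $\varphi$ and $\Pi$.

Expand $\frac12\int f_j(\Pi^2+\varphi'^2+\mu^2\varphi^2)$ as a series of symmetric terms coupling adjacent Fourier modes. On the polynomial vectors of the massive Fock space, which form a core for $L_j^\circ$, the series terminates and equals $L_j^\circ$ [1, Lemma 11.1.1]. On $\mathscr S$ it converges to $T(f_j)+\frac12\mu^2\int f_j{:}\varphi^2{:}$, so $L_j^\circ$ extends this operator. A change of Wick ordering only changes lower-order coefficients. Hence
$$L_j=T(f_j)+V(f_j)\quad\text{on }\mathscr S,\tag{2.1}$$
with $\varepsilon=1$ and a polynomial $p$ having the same leading term as $\mathscr P$. Conversely, every pair $(p,\varepsilon)$ arises from some $\mathscr P$.

**The conformal algebra.** For $f,g\in\operatorname{span}(1,f_1,f_2)$, the operators
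$$T(f)=\tfrac12\nabla^*\!\cdot f\nabla,\qquad M(f)=-i\langle f\varphi',\nabla\rangle\tag{2.2}$$
preserve $\mathscr S$. They are the usual Möbius generators of the free boson:
$$i[T(f),T(g)]=i[M(f),M(g)]=M(f'g-fg'),\qquad i[T(f),M(g)]=T(f'g-fg').\tag{2.3}$$
They span two commuting copies $\ell_m,\bar\ell_m$ ($m=0,\pm1$) of $\mathfrak{sl}_2$, with $\ell_0,\bar\ell_0\ge0$ and $T=\ell_0+\bar\ell_0$. In particular $\pm M(1)\le T$.

On the weight-$l$ space of a module with lowest weight $l_0\in[0,l]$,
$$\ell_1\ell_{-1}=(l-l_0+1)(l+l_0)\le l(l+2),\qquad \ell_{-1}\ell_1=(l-l_0)(l+l_0-1)\le l^2.$$
So $|\langle\Phi,\ell_{\pm1}\Psi\rangle|\le\|(\ell_0+1)^{1/2}\Phi\|\,\|\ell_0^{1/2}\Psi\|$. Up to phases, $P_1\pm iP_2$ is a sum of one $\ell_{\pm1}$ and one $\bar\ell_{\mp1}$. Cauchy–Schwarz gives
$$|\langle\Phi,(P_1\pm iP_2)\Psi\rangle|\le\|(T+2)^{1/2}\Phi\|\,\|T^{1/2}\Psi\|,\qquad \|(T+2)^{-1/2}P\Psi\|\le\|T^{1/2}\Psi\|.\tag{2.4}$$
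The same bounds hold with $T(f_j)$ in place of $P_j$.

**The energy.** Let $H=T+V(1)+b$, where $b$ is fixed in §3. This is the free Hamiltonian $H_0=T+\frac12\varphi_0^2$ plus a Wick polynomial with positive leading term. By the theory of hypercontractive semigroups [12; 13, §X.9], $H$ is self-adjoint and semibounded with compact resolvent. Its eigenvectors lie in $L^4$ of the ground state measure of $H_0$, and hence in $D(H_0)$.

Let $\mathscr F$ be the algebraic span of the eigenvectors. Approximating in $L^4$ by polynomials and applying $e^{-sH_0}$ with $s\downarrow0$, we get:

**(A)** Each $\Phi\in\mathscr F$ is a limit of vectors $\Phi_i\in\mathscr S$ such that $H_0\Phi_i\to H_0\Phi$, and $W\Phi_i\to W\Phi$ for every Wick polynomial $W$.

Thus (2.1) and (2.4) hold on $\mathscr F$. Commutator identities, read as identities of forms, also extend from $\mathscr S$ to $\mathscr F$.

**Lemma 2.1.** As forms on $\mathscr F$,
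$$i[L_j,H]=P_j,\qquad i[H,P_j]=2T(f_j)-L_j-\tfrac{\varepsilon^2}{4\pi}V_2(f_j).\tag{2.5}$$
Each $i[L_j,P_k]$ is a linear combination of terms $T$, $V(f)$, $V_2(f)$. For $\Phi\in\mathscr F$,
$$\langle\Phi,T\Phi\rangle-\tfrac{\varepsilon^2}{8\pi}\langle\Phi,V_2(1)\Phi\rangle=-\operatorname{Im}\langle L\Phi,P\Phi\rangle.\tag{2.6}$$

*Proof.* We compute on $\mathscr S$. By (2.2), $[T(f),V(g)]$ depends only on $f\nabla V(g)=\varepsilon fg\,{:}p'(u){:}$. So $[T(f_j),V(1)]=[T,V(f_j)]$. The $V$'s commute, and the first identity follows from (2.3).

Next, $iM(g)$ is the derivation along $g\varphi'$. Its mean-zero component preserves $\nu$ and so respects Wick ordering. Its constant component is $c=\frac1{2\pi}\int g\xi'$, and $\int c\,\xi(x)\,d\nu=-g'(x)/4\pi$. Wick ordering the product $c\,{:}p'(u){:}$ gives
$$i[M(g),V(f)]=-V((fg)')-\tfrac{\varepsilon^2}{4\pi}V_2(fg').$$
With (2.3) this yields the second identity, and also
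$$i[L_j,P_k]=\delta_{jk}T+V((f_jf_k')')-\tfrac{\varepsilon^2}{4\pi}V_2(f_jf_k).$$
Summing over $j=k$ and using $\sum_jf_j^2=1$ gives (2.6). ∎

## 3. Form bounds

We write $\langle A\rangle=\langle\Phi,A\Phi\rangle$ when the vector is clear.

**Lemma 3.1.** Let $\Phi\in\mathscr F$ be a unit vector, and let $\varphi$ have law $|\Phi|^2\,d\varphi_0\,d\nu$. Then $u=v+\varepsilon\eta$, where $\eta$ has law $\nu$ and $\mathbb E\|v'\|_2^2\le2\varepsilon^2\langle T\rangle$.

*Proof.* For $k\ge1$, consider the increasing map that transports the conditional law of $\varphi_k$, given $\varphi_0,\dots,\varphi_{k-1}$, to the Gaussian of variance $(2\omega_k)^{-1}$. Let $\eta_k$ be the image of $\varphi_k$. It is independent of the earlier variables, so $\eta$ has law $\nu$.

Combine Talagrand's transport inequality [14] with the Gaussian logarithmic Sobolev inequality. For a density $\rho$ relative to a one-dimensional Gaussian of variance $\sigma^2$, they bound the quadratic transport cost by $\sigma^4\int\rho'^2/\rho$. Taking marginals decreases this Fisher information. Hence $\mathbb E(\varphi_k-\eta_k)^2\le\omega_k^{-2}\|\partial_k\Phi\|^2$. Multiply by $\varepsilon^2\omega_k^2$ and sum over $k$. ∎

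Put $\mathcal E=1+\|v'\|_2^2+\|v\|_{2n}^{2n}$. The letter $Q$ denotes random variables with all moments bounded uniformly in $\Phi$ and $\varepsilon$. Call a random variable *negligible* if its modulus is at most $Q\mathcal E^{1-\gamma}$. The exponent $\gamma\in(0,\frac14]$ depends only on $n$ and may be decreased finitely often.

Take smooth, real, even Littlewood–Paley multipliers $\Gamma_m$, $m\ge0$, at frequency $2^m$, with $\sum_m\Gamma_m^2=1$. The $\Gamma_m$ and $S_J=\sum_{m\le J}\Gamma_m^2$ are uniformly bounded on every $L^r$. For $0<\delta<1/(4n^2)$ let
$$\|z\|_{\delta,r}=\|z\|_r+\sup_s|s|^{-\delta}\|z(\cdot+s)-z\|_r .$$
Since $\|v(\cdot+s)-v\|_\infty\le|s|^{1/2}\|v'\|_2$, interpolation gives $\|v\|_{\delta,2n}\le C\mathcal E^{1/(2n)+\delta}$.

The variance of $\Gamma_m{:}\eta^k{:}(x)$ is $O((1+m)^k)$. Hypercontractivity and Bernstein's inequality give $\|\Gamma_m{:}\eta^k{:}\|_\infty\le Q2^{\delta m/2}$, and so $|\int z\,{:}\eta^k{:}|\le Q\|z\|_{\delta,1}$. Hölder's inequality now shows:

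**(B)** Suppose $z$ is a fixed smooth function times at most $2n-1$ factors, each of $\|\cdot\|_{\delta,2n}$-norm at most $Q\mathcal E^{1/(2n)+\delta}$. Then $\int z\,{:}\eta^k{:}$ is negligible for $0\le k\le2n$.

We have ${:}p(u){:}=\sum_k\frac{\varepsilon^k}{k!}p^{(k)}(v)\,{:}\eta^k{:}$. By (B), $V(f)-\int fp(v)$ and $V_2(f)$ are negligible. Young's inequality gives $c\,\mathcal E\le\frac12\|v'\|_2^2+V(1)+Q$ with $c>0$. So we can fix $b$, independently of $\varepsilon$, such that
$$H\ge(1-\varepsilon^2)T+3,\qquad\mathbb E\mathcal E\le C\langle H\rangle.\tag{3.1}$$

For $E\ge1$ put
$$h=H/E,\qquad w=(1+h)^{-1/2},\qquad\|\Phi\|_E=\|w^{-1}\Phi\|,\qquad\hat P_j=P_j/E.$$
A negligible variable has expectation at most $C\langle H\rangle^{1-\gamma}\le CE^{1-\gamma}\|\Phi\|_E^2$ in modulus. Therefore
$$T\le H+CE^{1-\gamma}(1+h),\qquad\pm V_2(f)\le CE^{1-\gamma}(1+h),\qquad\pm V(f)\le CH.\tag{3.2}$$
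In particular $T$, $L_j$, $P_j$ and the commutators computed in §2 are form bounded by $CH$.

Write $A\approx B$ if $\|w^{-1}(A-B)w^{-1}\|\le C/E$.

**Lemma 3.2.** The following hold uniformly for $E\ge1$ and for $\chi$ in bounded subsets of $C_c^\infty(\mathbb R)$.

1. If $A=\hat P_j$ or $L_j/E$, and $|s|\le2$, then $w^{1-s}Aw^{1+s}$ is bounded.
2. $[\chi(h),\hat P_j]\approx0$ and $i[L_j,\chi(h)]\approx\chi'(h)\hat P_j$.
3. $\mathscr F$ is dense in $D(L_1)\cap D(L_2)$ in the graph norm.

*Proof.* The operator $wAw$ is bounded, and $\|[h,wAw]\|\le C/E$ by (2.5). This gives (1) for $s=\pm2$, and interpolation gives the rest.

With $r=(h-z)^{-1}$ we have
$$[r,\hat P_j]=-r[h,\hat P_j]r,\qquad i[L_j,r]=-r\hat P_jr=-r^2\hat P_j-r^2[h,\hat P_j]r.$$
Inserting these in the Helffer–Sjöstrand formula gives (2).

By (1), (2.5) and Nelson's commutator theorem [13, Theorem X.37], $L_j$ is essentially self-adjoint on $\mathscr F$. Take $\chi=1$ near $0$. Then $[L_j,\chi(h)]$ is uniformly bounded and tends to $0$ on $\mathscr F$ as $E\to\infty$. So $\chi(h)\Psi\to\Psi$ in the graph norm, which proves (3). ∎

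## 4. The virial inequality

**Proposition 4.1.** For $\Phi\in\mathscr F$ and $E\ge1$,
$$\tfrac23\langle H\rangle\le\langle T\rangle+CE^{1-\gamma}\|\Phi\|_E\big(\|\Phi\|_E+\varepsilon^{-1}\|L\Phi\|_E\big).$$

*Proof.* Let $\|\Phi\|=1$. Fix $\beta\in(\frac1n,\frac1{n-1})$. Choose $\theta<1$ close to $1$, and then $\delta$ small, so that
$$2n\theta(\beta-\delta)\ge2+2\delta,\qquad2\theta-\beta(2n-2\theta)\ge4n\delta.\tag{4.1}$$
Let $g$ be smooth and odd, with $g=0$ on $[-1,1]$, $0\le g'\le1$, and $g'=1$ outside $[-2,2]$. Put $A_m=2^{\beta m}$ and $g_m(s)=A_mg(s/A_m)$. For finite $J$ define
$$X=\sum_{m\le J}\Gamma_m\,g_m(\Gamma_mu),\qquad\mathsf N=\frac{\partial X}{\partial u}=\sum_{m\le J}\Gamma_m\,g_m'(\Gamma_mu)\,\Gamma_m .$$
Then $0\le\mathsf N\le1$. So $\tilde{\mathsf N}=\sum_jf_j\mathsf Nf_j$ also lies between $0$ and $1$. Put $Y_j=\varepsilon^{-1}f_jX$ and
$$D_j=\tfrac12(Y_j\cdot\Pi+\Pi\cdot Y_j)=-\tfrac i2(Y_j\cdot\nabla-\nabla^*\!\cdot Y_j).$$
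All constants below are independent of $J$.

*Step 1: the commutator.* On $\mathscr S$ only finitely many modes are involved, and the usual Schrödinger computation gives
$$\sum_ji[L_j,D_j]=\Pi\cdot\tilde{\mathsf N}\Pi-\langle\varphi',\mathsf N\varphi'\rangle-\int X\,{:}p'(u){:}-\tfrac14\sum_j(\nabla\cdot f_j\nabla)\operatorname{div}Y_j .$$
Here we used $\sum_jf_j(f_j\varphi')'=\varphi''$ and $X'=\mathsf Nu'$. Gaussian integration by parts gives
$$\langle\Pi\cdot\tilde{\mathsf N}\Pi\rangle=\langle\nabla^*\!\cdot\tilde{\mathsf N}\nabla\rangle-\langle\omega\varphi\cdot\tilde{\mathsf N}\omega\varphi\rangle+\langle\operatorname{div}(\tilde{\mathsf N}\omega\varphi)\rangle\le2\langle T\rangle+\langle\operatorname{div}(\tilde{\mathsf N}\omega\varphi)\rangle .$$

Let $c_{mj}(x)=O(2^m)$ and $d_{mj}(x)=O(4^m)$ be the diagonals of the kernels of $\Gamma_mf_j\Gamma_m$ and $\Gamma_mf_j\omega f_j\Gamma_m$. Then
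$$(\nabla\cdot f_j\nabla)\operatorname{div}Y_j=\varepsilon^2\sum_m\int c_{mj}^2\,g_m'''(\Gamma_mu),$$
$$\operatorname{div}(\tilde{\mathsf N}\omega\varphi)=\sum_{m,j}\int\Big(d_{mj}\,g_m'(\Gamma_mu)+c_{mj}\,g_m''(\Gamma_mu)\,\Gamma_mf_j\omega u\Big).$$
The integrands vanish outside $\Sigma_m=\{x:|\Gamma_mu(x)|\ge A_m\}$. Thus
$$-2\operatorname{Im}\langle L\Phi,D\Phi\rangle\le2\langle T\rangle-\mathbb E\!\int\! X\,{:}p'(u){:}+C\,\mathbb E\sum_{m\le J,\,j}\Big(4^m|\Sigma_m|+2^m\!\int_{\Sigma_m}\!|\Gamma_mf_j\omega u|\Big).\tag{4.2}$$
For fixed $J$, the operator $D_j$ is $H_0$-bounded, and the functions on the right are bounded by Wick polynomials. By (A), (4.2) extends to $\Phi\in\mathscr F$.

*Step 2: the last sum is negligible.* Chebyshev's inequality and (4.1) give
$$|\Sigma_m|\le CA_m^{-2n\theta}\|\Gamma_mu\|_{2n}^{2n\theta}\le Q\,\mathcal E^\theta\,2^{-(2+2\delta)m}.$$
Also $\|\Gamma_mf_j\omega v\|_2\le\mathcal E^{1/2}$ and $\|\Gamma_mf_j\omega\eta\|_\infty\le Q2^{(1+\delta)m}$. So the sum is at most $Q\mathcal E^{(1+\theta)/2}$.

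*Step 3: the potential term.* Write $X-S_Jv=\sum_{m\le J}\Gamma_mr_m$, where $r_m=g_m(\Gamma_mu)-\Gamma_mv$. From $|g_m(s)-s|\le2A_m$ we get $\|r_m\|_\infty\le QA_m$. From $|g_m(s)|\le(|s|-A_m)_+$ we get
$$|r_m|\le2|\Gamma_mv|+(|\Gamma_m\eta|-A_m)_+ .$$
The last term is at most $|\Gamma_m\eta|^{l+1}A_m^{-l}\le Q2^{-m}$ for large $l$, because $\delta<\beta$. Hence $\|r_m\|_2\le Q2^{-m}\mathcal E^{1/2}$. By (4.1),
$$\|r_m\|_{2n}^{2n}\le C\|r_m\|_\infty^{2n-2\theta}\|r_m\|_2^{2\theta}\le Q\,\mathcal E^\theta\,2^{-4n\delta m}.$$
Summing over $m$ gives $\|X-S_Jv\|_{\delta,2n}\le Q\mathcal E^{\theta/(2n)}$. By (B) and Hölder's inequality, $\int X\,{:}p'(u){:}-\int(S_Jv)\,p'(v)$ is negligible.

By dominated convergence, $\mathbb E\int(S_Jv)p'(v)\to\mathbb E\int vp'(v)$ as $J\to\infty$. Finally, $\int vp'(v)-2nV(1)$ is negligible.

*Step 4: the left side.* Step 3 also gives $\|X\|_2^2\le Q\mathcal E^{1/n}$. Apply this to both vectors in the second expression for $D_j$, and use $\|\nabla\Phi\|^2=2\langle T\rangle$. We get
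$$|\langle\Phi',D_j\Phi\rangle|\le C\varepsilon^{-1}E^{\frac12+\frac1{2n}}\|\Phi'\|_E\|\Phi\|_E .$$
This holds for $\Phi'\in\mathscr F$, and so for $\Phi'\in D(H^{1/2})$. By Lemma 3.2(1) we may take $\Phi'=L_j\Phi$.

Letting $J\to\infty$ in (4.2) gives $n\langle V(1)\rangle\le\langle T\rangle$ up to the stated error. Since $n/(n+1)\ge\frac23$, the proposition follows. ∎

## 5. The Hardy inequality

We first work in a window of energies.

**Lemma 5.1.** Let $E\ge1$ and $\Phi\in\operatorname{Ran}1_{[1,6/5]}(h)$. Up to errors bounded by $C\varepsilon^{-1}E^{1-\gamma}(\|\Phi\|^2+\|L\Phi\|^2)$,
$$\|H^{-1/2}P\Phi\|^2\le\langle H\rangle,\qquad\tfrac13\langle H\rangle+\tfrac23\|H^{-1/2}P\Phi\|^2\le\langle T\rangle.$$

*Proof.* Normalise $\|\Phi\|^2+\|L\Phi\|^2=1$, and write $\preceq$ for inequality up to $C\varepsilon^{-1}E^{-\gamma}$. Let $I=(0.95,1.25)$. Choose real functions $\rho\in C_c^\infty(I)$ and $\chi\in C_c^\infty(\mathbb R)$, with $\rho=1$ on $[1,\frac65]$ and $\chi=1$ on $I$. The operators
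$$b_j=\chi(h)\hat P_j\chi(h),\qquad q=b_1^2+b_2^2,\qquad\hat T=E^{-1}\chi(h)T\chi(h)$$
are uniformly bounded. By (2.3), Lemma 2.1 and Lemma 3.2,
$$\|[h,b_j]\|+\|[b_1,b_2]\|\le C/E,\qquad\|[L_j,b_k]\|\le C.\tag{5.1}$$

For $F\in C_c^\infty(\mathbb R^2)$ define $F(h,q)=\int\hat F(s,t)e^{ish}e^{itq}\,ds\,dt$. Modulo $O(1/E)$, this is a $*$-homomorphism whose range commutes with the $b_j$. Put $\mathcal L(F)=\operatorname{Re}\langle\Phi,F(h,q)\Phi\rangle$. We use the same notation for $F$ smooth on $I\times\mathbb R$, after multiplying by $\rho(h)$ and by a cutoff equal to $1$ on the spectrum of $q$. For real $F$ we have $0\preceq\mathcal L(F^2)$.

Call a bounded family of vectors *localised* if it lies within $O(1/E)$ of $\operatorname{Ran}1_I(h)$. By (5.1), every vector obtained from $\Phi$ by applying operators $b_j$ and $F(h,q)$ is localised. For localised $x,y$,
$$\langle b_jx,\hat Ty\rangle=\langle x,\hat Tb_jy\rangle+O(1/E),\tag{5.2}$$
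$$2|\langle x,(b_1+ib_2)y\rangle|\preceq\langle x,\hat Tx\rangle+\langle y,\hat Ty\rangle,\qquad\langle x,\hat Tx\rangle\preceq\langle x,h\chi(h)x\rangle.\tag{5.3}$$
To see this we may take $x,y\in\operatorname{Ran}1_I(h)$. Then (5.3) follows from (2.4) and (3.2). For (5.2), use $\|(1-\chi(h)^2)\hat P_jx\|_E=O(1/E)$, from Lemma 3.2(2), and $i[T,P_j]=T(f_j)$.

Differentiate $\langle e^{-i(t-s)q}x,\hat Te^{isq}y\rangle$ in $s$. The errors in (5.2) grow polynomially in $t$, so (5.2) also holds with $b_j$ replaced by a real smooth function of $q$.

Let $F$ be real and vanish for $q\le0.4$. Put $y=F(h,q)\Phi$ and $x=(b_1+ib_2)q^{-1/2}y$, where $q^{-1/2}$ is modified smoothly below $0.4$. Modulo $O(1/E)$,
$$\langle x,\hat Tx\rangle=\langle y,\hat Ty\rangle,\qquad\langle x,(b_1+ib_2)y\rangle=\mathcal L(\sqrt q\,F^2).$$
So (5.3) gives
$$\mathcal L(\sqrt q\,F^2)\preceq\langle y,\hat Ty\rangle\preceq\mathcal L(hF^2).\tag{5.4}$$

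Choose real smooth functions of $q$ with $\vartheta_1^2+\vartheta_2^2=1$, $\vartheta_1=0$ for $q\ge0.45$, and $\vartheta_2=0$ for $q\le0.4$. By (5.1) and Lemma 3.2, the vector $x=\rho(h)\vartheta_1(q)\Phi$ satisfies $\|Lx\|_E\le C$. Proposition 4.1 gives $\frac23\mathcal L(h\vartheta_1^2)\preceq\langle x,\hat Tx\rangle$. Add (5.4) with $F=\vartheta_2$ and use (5.2):
$$\mathcal L\big(\tfrac23h\vartheta_1^2+\sqrt q\,\vartheta_2^2\big)\preceq\langle T\rangle/E.$$
Now use the identities
$$h-\frac qh=\vartheta_1^2\,\frac{h^2-q}h+(h-\sqrt q)\,\vartheta_2^2\,\frac{h+\sqrt q}h,$$
$$\tfrac23h\vartheta_1^2+\sqrt q\,\vartheta_2^2-\frac h3-\frac{2q}{3h}=\vartheta_1^2\,\frac{h^2-2q}{3h}+(h-\sqrt q)\,\vartheta_2^2\,\frac{2\sqrt q-h}{3h}.$$
For $h\in I$, each fraction on the right is strictly positive on the support of its cutoff. So both right sides have the form $F_1^2+(h-\sqrt q)F_2^2$ with smooth $F_i$. By (5.4), $\mathcal L$ of each is $\succeq0$.

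Finally, $\mathcal L(h)=\langle H\rangle/E$ and $\mathcal L(q/h)=\|H^{-1/2}P\Phi\|^2/E$, up to $O(E^{-1/2})$. For the second relation use Lemma 3.2(2) and $h^{-1/2}\le E^{1/2}$. ∎

**Proposition 5.2.** There are constants $C,C_0$ such that, for $\Psi\in D(L_1)\cap D(L_2)$,
$$\|L\Psi\|^2\ge\Big\langle\Psi,\Big(\frac14+\frac1{4(10+\log H)^2}-C\varepsilon^{-C_0}H^{-\gamma}\Big)\Psi\Big\rangle .$$

*Proof.* By Lemma 3.2(3) we may take $\Psi\in\mathscr F$. Put $B_j=H^{-1}P_j$ and
$$\mathcal R=\varepsilon^{-1}\big(\|H^{-\gamma/2}\Psi\|^2+\|H^{-\gamma/2}L\Psi\|^2\big).$$
Call a smooth function $\alpha$ on $[1,\infty)$ *admissible* if $\inf\alpha>0$ and every $\lambda^k\alpha^{(k)}(\lambda)$ is bounded. Fix a real $\zeta\in C_c^\infty((1,\frac65))$ with $\int\zeta^2\,ds/s=1$. Put
$$G_E(\lambda)=\zeta(\lambda/E)\,(E\alpha(\lambda)/\lambda)^{1/2},\qquad\Phi_E=G_E(H)\Psi .$$
For $\lambda\ge3$,
$$\int_1^\infty G_E^2\,\frac{dE}{E^2}=\frac\alpha\lambda,\qquad\int_1^\infty G_EG_E'\,\frac{dE}{E^2}=\frac{\lambda\alpha'-\alpha}{2\lambda^2}.$$
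By Lemma 3.2(2), up to vectors of norm $O(E^{-1}\|w\Psi\|)$,
$$\hat P_j\Phi_E=G_E(H)\,hB_j\Psi,\qquad L_j\Phi_E=G_E(H)L_j\Psi-iG_E'(H)\,HB_j\Psi .$$
All these vectors have norm $O(\|w\Psi\|+\|wL\Psi\|)$. Also $\int_1^\infty E^{-\gamma}w^2\,dE/E\le CH^{-\gamma}$.

Write $\alpha$ for $\alpha(H)$. Up to errors $O(\mathcal R)$ we therefore have
$$\int\langle\Phi_E,H\Phi_E\rangle\frac{dE}{E^2}=\langle\Psi,\alpha\Psi\rangle,\qquad\int\|H^{-1/2}P\Phi_E\|^2\frac{dE}{E^2}=\langle B\Psi,\alpha B\Psi\rangle,$$
$$\int\langle\Phi_E,T\Phi_E\rangle\frac{dE}{E^2}=-\operatorname{Im}\langle L\Psi,\alpha B\Psi\rangle+\tfrac12\langle B\Psi,(\alpha-H\alpha')B\Psi\rangle .$$
The last line uses (2.6) and the bound on $V_2$ in (3.2). Integrating Lemma 5.1 gives
$$\langle B\Psi,\alpha B\Psi\rangle\le\langle\Psi,\alpha\Psi\rangle+C\mathcal R,\tag{5.5}$$
$$\tfrac23\langle\Psi,\alpha\Psi\rangle+\langle B\Psi,(\tfrac13\alpha+H\alpha')B\Psi\rangle\le2|\langle L\Psi,\alpha B\Psi\rangle|+C\mathcal R.\tag{5.6}$$

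Take $\alpha=\frac12-\frac12(10+\log\lambda)^{-1}$. Then $\alpha_1=\alpha^2-\frac13\alpha-\lambda\alpha'\ge0.04$ is also admissible. Add (5.5) for $\alpha_1$ to (5.6) for $\alpha$:
$$\langle\Psi,(\alpha-\alpha^2+H\alpha')\Psi\rangle+\|\alpha B\Psi\|^2\le2|\langle L\Psi,\alpha B\Psi\rangle|+C_1\mathcal R.\tag{5.7}$$
Here $\alpha-\alpha^2+\lambda\alpha'=\frac14+\frac14(10+\log\lambda)^{-2}$.

It remains to absorb $\mathcal R$. Let $\sigma=\min(\frac12,C_1\varepsilon^{-1}H^{-\gamma})$. The minimum equals $\frac12$ only where $H\le(2C_1/\varepsilon)^{1/\gamma}$, and $H^{-3/2}L_jH^{1/2}$ is bounded by Lemma 3.2(1). So
$$C_1\mathcal R\le\langle L\Psi,\sigma L\Psi\rangle+C\varepsilon^{-C_0}\|H^{-\gamma/2}\Psi\|^2 .$$
Moreover,
$$2|\langle L\Psi,\alpha B\Psi\rangle|\le\langle L\Psi,(1-\sigma)L\Psi\rangle+\langle\alpha B\Psi,(1+2\sigma)\alpha B\Psi\rangle .$$
Lemma 3.2(1) also gives $\|H^{-\gamma/2}B\Psi\|\le C\|H^{-\gamma/2}\Psi\|$. Inserting these three bounds in (5.7) proves the claim. ∎

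## 6. Proofs of Theorem 1 and Corollary 2

**Finiteness.** On rotation-invariant vectors, $\mathcal C$ is the operator of the closed form $\|L\Psi\|^2$. For large $E$, Proposition 5.2 gives $\|L\Psi\|^2>\frac14\|\Psi\|^2$ for all nonzero $\Psi\in\operatorname{Ran}1_{[E,\infty)}(H)$ in the form domain. This subspace has finite codimension.

So, among rotation-invariant vectors, the spectral subspace of $\mathcal C$ for $[0,\frac14]$ is finite-dimensional. The kernel of $\mathcal C$ there is $\mathbb C\Omega$. The direct integral decomposition of $U$ and the list in §1.1 now give the decomposition in Theorem 1.

**The tempered part.** Put $L_\pm=L_1\pm iL_2$. The principal series $\mathsf P_\Delta$ has an orthonormal basis $\mathsf v_s$, $s\in\mathbb Z$, with $K\mathsf v_s=s\mathsf v_s$ and $L_\pm\mathsf v_s=(s\pm\Delta)\mathsf v_{s\pm1}$.

Let $\mathcal V$ be a unitary module for $K,L_1,L_2$, spanned algebraically by countably many eigenvectors of $K$. Call $\mathcal V$ *approximated* if there are linear maps $I_r:\mathcal V\to\mathscr S$, commuting with $K$, such that for every $x\in\mathcal V$
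$$\|I_rx\|\to\|x\|,\qquad L_jI_rx-I_rL_jx\to0 .$$
The trivial module is approximated. Indeed, by Lemma 3.2(3) and (A), $\Omega$ is a graph-norm limit of vectors in $\mathscr S$, and we can average these over rotations.

**Lemma 6.1.** If $\mathcal V$ is approximated, then so is $\mathcal V\otimes\operatorname{span}(\mathsf v_s)$, by maps that tend weakly to $0$.

*Proof.* Let $c_k^*$ create the mode $e^{ikx}$ in $L^2(\nu)$. For $|k|\ge2$ we have $[T(e^{\pm ix}),c_k^*]=\sqrt{k(k\pm1)}\,c_{k\pm1}^*$. Take $\chi\in C_c^\infty((0,1))$ with $\|\chi\|_2=1$. For large $\Lambda$ and $R$ put
$$z(k)=\Lambda^{-1/2}k^{-\Delta}\chi\big(\Lambda^{-1}\log(k/R)\big),\qquad J_s=\sum_{k>0}(-1)^kz(k)\,c^*_{k+s}c^*_{-k}.$$
Fix $\Lambda$ and let $R\to\infty$. On vectors of bounded particle number, the $J_s$ tend weakly to $0$ and are asymptotically isometric with orthogonal ranges.

The commutator $[T(e^{\pm ix}),J_s]$ has the form of $J_{s\pm1}$, with $z$ replaced by $sz\mp kz'+O(k^{-3/2})$. In $\ell^2$ this differs from $(s\pm\Delta)z$ by $O(\Lambda^{-1})+o(1)$.

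Next, $[V(f),c_k^*]$ is a constant times $|k|^{-1/2}$ times a Fourier coefficient of $f\,{:}p'(u){:}$. The Fourier coefficients of ${:}\xi^l{:}$ tend to $0$ in every $L^r(\nu)$ with $r<\infty$, because its covariance is integrable. Hence, for $\Phi\in\mathscr S$,
$$\|[V(f),J_s]\Phi\|\le o(1)\sum_k|z(k)|k^{-1/2}=o(1).$$
Map $x\otimes\mathsf v_s$ to $J_sI_rx$, and take a diagonal sequence in $r,\Lambda,R$. ∎

So $\mathsf P_\Delta$ is approximated. For $\Psi_r=I_r\mathsf v_0$ and $\Phi\in D(L_1)\cap D(L_2)$,
$$\langle L\Phi,L\Psi_r\rangle-\Delta(1-\Delta)\langle\Phi,\Psi_r\rangle=o(1)(\|\Phi\|+\|L\Phi\|).$$
Thus $\Delta(1-\Delta)$ lies in the spectrum of $\mathcal C$ on rotation-invariant vectors, and $\mathsf P_\Delta$ lies in the support of $U_{\rm temp}$.

Applying the lemma again, $\mathsf P_\Delta\otimes\mathsf P_\Delta$ is approximated. It contains each $\mathsf D_k^+$ [19]. The lowest weight vector is $\sum_sx_s\mathsf v_s\otimes\mathsf v_{k-s}$, where
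$$(s-\Delta)x_s=(s-k-1+\Delta)x_{s-1},$$
so $x_s=O(|s|^{-k})$. If we cut this sum off smoothly at $|s|\sim S$, then $L_-$ of it has norm $O(S^{1/2-k})$. Hence there are unit vectors $\Psi_r$, tending weakly to $0$, with $K\Psi_r=k\Psi_r$ and $L_-\Psi_r\to0$.

On the eigenspace $K=k$ we have $L_-^*L_-=\mathcal C+k(k-1)$. This vanishes exactly on the copies of $\mathsf D_k^+$. On all other components it is bounded away from $0$, by the finiteness already proved. So its kernel is infinite-dimensional. The same argument applies to $\mathsf D_k^-$. This proves Theorem 1. ∎

**Proof of Corollary 2.** Matrix coefficients of smooth vectors are $O(e^{-\Delta|t|})$ in $\mathsf C_\Delta$, and $O((1+|t|)e^{-|t|/2})$ in tempered representations [18]. This gives (1).

The first assertion of (2) follows from the finiteness above. For the second, work in the massive Fock space with vacuum $\Omega_\circ$. Since $e^{-\kappa Q_+}\le1+e^{-Q_+}$ for $\kappa\le1$, we have $\Omega\to\Omega_\circ$ in $L^4$. So $\varphi(1)\Omega\to\Psi_\circ:=\varphi(1)\Omega_\circ$ in norm.

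We have $\sum_j(L_j^\circ)^2\Psi_\circ=\mu^2\Psi_\circ$. Also $L_j-L_j^\circ=O(\kappa)$ on $\Psi_\circ$ and on $L_j^\circ\Psi_\circ$. Hence
$$\langle L\Phi,L\Psi_\circ\rangle-\mu^2\langle\Phi,\Psi_\circ\rangle=O(\kappa)(\|\Phi\|+\|L\Phi\|).$$
That is, $\|(\mathcal C+1)^{-1/2}(\mathcal C-\mu^2)\Psi_\circ\|=O(\kappa)$. Therefore $\varrho\to\|\Psi_\circ\|^2\delta_{\mu^2}$ weakly. ∎

## 7. Proof of Theorem 3

Let $\varepsilon\le\frac12$. Rescale the zero mode to identify $\mathcal H$ with $L^2(da)\otimes L^2(\nu)$. Then
$$T=-\frac{\varepsilon^2}{4\pi}\partial_a^2+d\Gamma(\omega).$$
Put $\|\Psi\|_*=\|\Psi\|+\varepsilon^{-1}\|L\Psi\|$, $R=(H+E)^{-1}$ and $Z=ER$.

**Lemma 7.1.** There is $E_0$ such that, for $E\ge E_0$, $\Psi\in\mathscr F$ and $y=Z^2\Psi$,
$$\|Z\Psi\|_*\le C\|\Psi\|_*,\qquad\langle y,Ty\rangle\le C\varepsilon^2E\|\Psi\|_*^2,\qquad\|Ly\|_E\le C\varepsilon\|\Psi\|_* .$$

*Proof.* Let $\|\Psi\|_*=1$ and $x=Z\Psi$, so that $\langle x,Hx\rangle\le E$. By (2.5), $L_jx=ZL_j\Psi+iRP_jx$. Then (2.6) gives
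$$\langle x,Tx\rangle-\|R^{1/2}Px\|^2\le\varepsilon\|ZPx\|+C\varepsilon^2E.\tag{7.1}$$
By (3.1), $H^{-1}\le(1-\varepsilon^2)^{-1}(T+2)^{-1}$. So (2.4) gives $\|H^{-1/2}Px\|^2\le\langle x,Tx\rangle+C\varepsilon^2E$.

Since $H^{-1}-R\ge Z^2/E$, the left side of (7.1) is at least $E^{-1}\|ZPx\|^2-C\varepsilon^2E$. Hence $\|ZPx\|\le C\varepsilon E$. This proves the first bound, and shows that the left side of (7.1) is at most $C\varepsilon^2E$.

Apply this to $x$ in place of $\Psi$. We get $\|Ly\|\le C\varepsilon$ and
$$\langle y,Ty\rangle\le\|R^{1/2}Py\|^2+C\varepsilon^2E.$$
Now $P_jy=ZP_jx+R[H,P_j]y$. By (2.5), (2.4) and (3.2),
$$\|R^{1/2}Py\|\le C\varepsilon E^{1/2}+CE^{-1}\big(\|T^{1/2}y\|+\|Ly\|+\varepsilon^2E^{1/2}\big).$$
For large $E$ the last two inequalities give $\langle y,Ty\rangle+\|R^{1/2}Py\|^2\le C\varepsilon^2E$. Finally, $\|Ly\|_E\le\|Lx\|+E^{-1/2}\|R^{1/2}Py\|\le C\varepsilon$. ∎

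**Lemma 7.2.** Let $\varepsilon\to0$ along a sequence, with $\|\Psi_\varepsilon\|_*$ bounded. Then a subsequence of $\Psi_\varepsilon$ converges in norm to a vector of the form $\psi\otimes1$.

*Proof.* We may assume $\Psi_\varepsilon\in\mathscr F$. Put $y=Z^2\Psi_\varepsilon$. Proposition 4.1 and Lemma 7.1 give $\langle y,hy\rangle\le C(\varepsilon^2+E^{-\gamma})$. Hence
$$\|1_{[E,2E]}(H)\Psi_\varepsilon\|^2\le C(\varepsilon^2+E^{-\gamma})\qquad(E\ge E_0).$$
At the scale $E=E_1:=\varepsilon^{-(C_0+2)/\gamma}$, apply Proposition 5.2 to $(1-Z)\Psi_\varepsilon$. We have $\|L(1-Z)\Psi_\varepsilon\|\le C\varepsilon$ and $(1-Z)^2H^{-\gamma}\le E_1^{-\gamma}$. So $\|1_{[E_1,\infty)}(H)\Psi_\varepsilon\|\le C\varepsilon$. Summing over the dyadic shells below $E_1$ gives
$$\|1_{[E,\infty)}(H)\Psi_\varepsilon\|^2\le C\big(E^{-\gamma}+\varepsilon^2\log(1/\varepsilon)\big).$$
Therefore $\limsup_{\varepsilon\to0}\|\Psi_\varepsilon-y\|$ tends to $0$ as $E\to\infty$.

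Now fix $E$. By Lemma 7.1, $\|\partial_ay\|$ is bounded and $\langle y,d\Gamma(\omega)y\rangle=O(\varepsilon^2)$. Since $a$ is the mean of $v$, (3.1) gives $\langle y,a^{2n}y\rangle\le CE$. By Rellich's theorem the vectors $y$ are precompact, with limit points in $L^2(da)\otimes1$. A diagonal argument finishes the proof. ∎

**The limiting form.** Let $\mathsf d=\partial_a+2\pi p'$. Multiplication by $e^{-2\pi p}$ identifies the operator in §1.2 with $\mathsf d^*\mathsf d/4\pi$ on $L^2(da)$. This operator has compact resolvent, simple eigenvalues $\lambda_k$, normalised eigenfunctions $\psi_k$, and form core $C_c^\infty$.

Put $\xi_j=\int f_j\xi$, which has variance $\pi/2$. On a fixed vector, $V(f_j)=\varepsilon p'(a)\xi_j+O(\varepsilon^2)$. For $g\in C_c^\infty(\mathbb R)$ we have $\nabla g(a)=\frac\varepsilon{2\pi}g'(a)$. So (2.2) gives, in norm,
$$\varepsilon^{-1}L_jg\to\tfrac1{2\pi}(\mathsf dg)\,\xi_j,\qquad\varepsilon^{-1}\sum_jL_j(g\xi_j)\to\tfrac12\mathsf d^*g+\tfrac1{2\pi}(\mathsf dg)\sum_j{:}\xi_j^2{:}\,.\tag{7.2}$$
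The first limit shows that $\varepsilon^{-2}\|Lg\|^2\to\|\mathsf dg\|^2/4\pi$.

Suppose $\Psi_\varepsilon\to\psi\otimes1$. Pairing the second limit with $\Psi_\varepsilon$ gives
$$\tfrac12|\langle\mathsf d^*g,\psi\rangle|\le\sqrt\pi\,\|g\|\liminf\varepsilon^{-1}\|L\Psi_\varepsilon\|.$$
Hence
$$\|\mathsf d\psi\|^2/4\pi\le\liminf\varepsilon^{-2}\|L\Psi_\varepsilon\|^2.\tag{7.3}$$

**Eigenvalues.** Let $0=\mathsf c_0\le\mathsf c_1\le\cdots$ be the min–max values of $\mathcal C$ on rotation-invariant vectors. The trial vectors $g\otimes1$ give $\limsup\mathsf c_k/\varepsilon^2\le\lambda_k$. For small $\varepsilon$ we thus have $\mathsf c_k<\frac14$. By Theorem 1, $\mathsf c_k=\Delta_k(1-\Delta_k)$ is an eigenvalue, where $\Delta_0=0$. In particular $N\to\infty$.

Let $\Psi_{k,\varepsilon}$ be corresponding orthonormal eigenvectors, with $\Psi_{0,\varepsilon}=\Omega$. By Lemma 7.2 they converge along subsequences to an orthonormal system in $L^2(da)\otimes1$. Applying (7.3) to linear combinations gives $\lambda_k\le\liminf\mathsf c_k/\varepsilon^2$. So $\Delta_k/\varepsilon^2\to\lambda_k$.

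By (7.3) and induction on $k$, the limit vectors are eigenfunctions. With suitable phases, $\Psi_{k,\varepsilon}\to\psi_k\otimes1$.

**Correlations.** We have $\varepsilon\varphi(f)=a+\varepsilon\int f\xi$. So
$$F_i(\varepsilon\varphi(f))\Omega\to F_i\psi_0\otimes1=\sum_kF_{ik}\,\psi_k\otimes1,\qquad F_{ik}=\langle\psi_k,F_i\psi_0\rangle.$$
The vectors $\Psi_{k,\varepsilon}$ generate mutually orthogonal irreducible subrepresentations. Their diagonal matrix coefficients are the spherical functions
$$\langle\Psi_{k,\varepsilon},e^{isL_1}\Psi_{k,\varepsilon}\rangle=\frac1{2\pi}\int_0^{2\pi}(\cosh s+\sinh s\cos x)^{-\Delta_k}dx .$$
For $s\ge0$ the bracket lies between $e^s\cos^2(x/2)$ and $e^s$. So at $s=t/\varepsilon^2$ the right side tends to $e^{-\lambda_kt}$.

Truncate the expansions and use the unitarity of $e^{isL_1}$ to control the tails. The correlation in Theorem 3 then converges to
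$$\sum_k\overline{F_{1k}}F_{2k}\,e^{-\lambda_kt}=\mathbb E\big[\overline{F_1(a_0)}F_2(a_t)\big].\qquad∎$$

## References

1. J. C. A. Barata, C. D. Jäkel, J. Mund, *The $\mathscr P(\varphi)_2$ model on de Sitter space*, Mem. Amer. Math. Soc. 281 (2023); arXiv:1607.02265.
2. R. Figari, R. Høegh-Krohn, C. R. Nappi, *Interacting relativistic boson fields in the de Sitter universe with two space-time dimensions*, Commun. Math. Phys. 44 (1975).
3. C. D. Jäkel, J. Mund, *The Haag–Kastler axioms for the $\mathscr P(\varphi)_2$ model on the de Sitter space*, Ann. Henri Poincaré 19 (2018).
4. H. J. Borchers, D. Buchholz, *Global properties of vacuum states in de Sitter space*, Ann. Inst. H. Poincaré Phys. Théor. 70 (1999); arXiv:gr-qc/9803036.
5. J. Penedones, K. Salehi Vaziri, Z. Sun, *Hilbert space of quantum field theory in de Sitter spacetime*, arXiv:2301.04146.
6. M. Loparco, J. Penedones, K. Salehi Vaziri, Z. Sun, *The Källén–Lehmann representation in de Sitter spacetime*, arXiv:2306.00090.
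7. S. Hollands, *Correlators, Feynman diagrams, and quantum no-hair in deSitter spacetime*, arXiv:1010.5367.
8. D. Marolf, I. A. Morrison, *The IR stability of de Sitter QFT: results at all orders*, arXiv:1010.5327.
9. A. A. Starobinsky, J. Yokoyama, *Equilibrium state of a self-interacting scalar field in the de Sitter background*, Phys. Rev. D 50 (1994).
10. V. Gorbenko, L. Senatore, *$\lambda\phi^4$ in dS*, arXiv:1911.00022.
11. M. Beneke, A. F. Sanfilippo, *On the analytic continuation and asymptotic behaviour of the two-point function in massless $\phi^4$-theory in Euclidean de Sitter space*, arXiv:2610.17215.
12. B. Simon, R. Høegh-Krohn, *Hypercontractive semigroups and two dimensional self-coupled Bose fields*, J. Funct. Anal. 9 (1972).
13. M. Reed, B. Simon, *Methods of Modern Mathematical Physics II*, Academic Press, 1975.
14. M. Talagrand, *Transportation cost for Gaussian and other product measures*, Geom. Funct. Anal. 6 (1996).
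15. G. Da Prato, A. Debussche, *Strong solutions to the stochastic quantization equations*, Ann. Probab. 31 (2003).
16. N. Barashkov, M. Gubinelli, *A variational method for $\Phi^4_3$*, Duke Math. J. 169 (2020).
17. D. L. Donoho, I. M. Johnstone, *Ideal spatial adaptation by wavelet shrinkage*, Biometrika 81 (1994).
18. M. Ratner, *The rate of mixing for geodesic and horocycle flows*, Ergodic Theory Dynam. Systems 7 (1987).
19. L. Pukánszky, *On the Kronecker products of irreducible representations of the $2\times2$ real unimodular group I*, Trans. Amer. Math. Soc. 100 (1961).
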